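\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\NN}{\mathscr N}
\DeclareMathOperator{\erfc}{erfc}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Needle crystals without anisotropy]{Steady needle crystals in the Stefan problem with isotropic surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the two-dimensional symmetric model of solidification with the Gibbs-Thomson law. According to the theory of microscopic solvability, a steady needle crystal needs crystalline anisotropy. We prove that, for every undercooling $\Delta<1$ close enough to $1$, the isotropic problem has smooth needle crystals with Ivantsov tails, and that their number tends to infinity as $\Delta\to1$. Their tip is split by a shallow groove. First, we solve a third-order differential equation which governs the tip near the threshold of absolute stability. Second, we continue its solutions to exact solutions of the nonlocal front equation on the whole line.
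\end{abstract}

\maketitle

\section{Introduction}

A crystal which grows into its undercooled melt has to get rid of its latent heat by diffusion. It does so by forming dendrites, whose nearly parabolic tips advance at a constant speed $V$ (see \cite{Langer}). The standard description is the symmetric model, in which both phases have the same thermal diffusivity $D_{th}$. In the moving frame, with lengths referred to $D_{th}/V$, a steady crystal $\{z<\zeta(x)\}$ and the scaled temperature $u$ satisfy
\begin{align}
&u_{xx}+u_{zz}+u_z=0, && z\neq\zeta(x),\label{S1}\\
&u=\Delta-d\kappa, && z=\zeta(x),\label{S2}\\
&\partial_nu|_{\rm solid}-\partial_nu|_{\rm liquid}=n_z, && z=\zeta(x),\label{S3}\\
&u\to0, && |(x,z)|+z\to+\infty.\label{S4}
\end{align}
Here $\Delta\in(0,1)$ is the undercooling, $n$ is the upward normal and $\kappa=-\zeta''/(1+\zeta'^2)^{3/2}$ is the curvature. Further, $d=d_0V/D_{th}$, where $d_0$ is the capillary length. Thus $d$ is an unknown which measures the speed. Surface tension is \emph{isotropic} when $d_0$ does not depend on $n$, and we assume this throughout.

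For $d_0=0$, Ivantsov \cite{Iv} (see also \cite{HC}) found the fronts $\zeta=-x^2/(4P)$, where the P\'eclet number $P$ is the root of
\begin{equation}\label{Iv}
\Delta=\sqrt{\pi P}\,e^{P}\erfc\sqrt P.
\end{equation}
These solutions leave $V$ undetermined. The needle crystal problem asks for smooth solutions with $d>0$ and the same parabolic behaviour at infinity.

Numerical computations \cite{Meiron} and formal asymptotics beyond all orders \cite{BP,CCRL,Tanveer} led to the conclusion that isotropic surface tension destroys the Ivantsov family, and that anisotropy is needed to restore a discrete set of needles. We refer to the surveys \cite{BM,KKL}; the paper \cite{CCRL} deals with large undercooling. Nonexistence of monotone profiles has been proved for a local geometric model \cite{AM,KS,Troy}. For a one-sided model with small surface tension, Xie has adapted the rigorous complex-variable method of \cite{XT}, with conclusions in agreement with the formal theory. On the other hand, simulations \cite{IMK} and formal analysis \cite{BB} indicate that steady growth without anisotropy can occur through \emph{doublons}, pairs of fingers separated by a long liquid channel. As far as we know, no steady crystal solving \eqref{S1}-\eqref{S4} with isotropic $d>0$ has been proved to exist, for any $\Delta\in(0,1)$.

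Our aim is to construct such crystals. They are smooth entire graphs, without a liquid channel.

\begin{theorem}\label{thm:1}
For every $n\ge1$ there exist $\e_n\in(0,1)$ and $C_n>1$ such that, if $0<\e:=1-\Delta<\e_n$, Problem \eqref{S1}-\eqref{S4} has $n$ classical solutions $(d,\zeta,u)$ with distinct values of $\zeta''(0)$. Each of them has the following properties.
\begin{enumerate}[\rm (a)]
\item $\zeta\in C^\infty(\R)$ is even and $u$ is bounded.
\item $\zeta''(x)\to-1/(2P)$ as $|x|\to\infty$, where $P$ is given by \eqref{Iv}.
\item $\sqrt\e\le1-d\le C_n\sqrt\e$.
\item $\zeta''(0)>0$. There is a point $x_{\rm tip}$, with $C_n^{-1}\le\e^{1/4}x_{\rm tip}\le C_n$, such that $\zeta'(x_{\rm tip})=0$ and $\zeta''<0$ on $[x_{\rm tip},+\infty)$.
\end{enumerate}
\end{theorem}

Hence anisotropy is not necessary for the existence of a steady needle. This does not contradict the predictions on convex needles close to a parabola: our crystals have a groove on the axis, and $d$ is not small. We make no claim about their stability.

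The value $d=1$ is the threshold of absolute stability of a planar front. Let us set $d=1-\mu$, $p=-\zeta'$ and $w=p'$. When $\mu\sim\e^{1/2}$, $p\sim\e^{1/4}$ and $x\sim\e^{-1/4}$, the front is governed at leading order by the local equation
\begin{equation}\label{ode}
p'=w,\qquad 3w''=\NN(p,w,w'):=\e+3w^2+4pw'-g(p)w,
\end{equation}
where $g(p)=\mu+\frac32p^2$. Equations of this type were derived formally for directional solidification in \cite{BD,KMM}.

The plan of the paper is the following. After fixing the notation in Section \ref{sect-2}, we reduce the problem in Section \ref{sect-3} to a single equation for the front and compute its symbols. In Section \ref{sect-4} we solve \eqref{ode} by shooting from the bottom of the groove. The orbit spirals around the only trajectory which can be continued to a needle. This rotation compensates the exponentially small mismatch at the tip.

In Section \ref{sect-5} we pass from \eqref{ode} to the full problem. The slope of a needle is unbounded, so the long-wave approximation holds only near the tip. There we multiply the equation by a function of $\sqrt{1-4\partial_x^2}$ which turns its linear part into a differential operator. This device is used by Brauner, Hulshof, Lorenzi and Sivashinsky \cite{BHLS} to derive the Kuramoto-Sivashinsky equation from a flame front model. On the flanks we invert the symbol frozen at the local slope. The Appendix contains the proof of a global result on \eqref{ode} with $\e=0$.

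\section{Some notation and tools}\label{sect-2}

We set $\jb x=(1+x^2)^{1/2}$. We write $a\asymp b$ when $a/b$ lies between two positive constants. A Fourier multiplier $T$, its symbol (defined by $Te^{i\xi x}=T(\xi)e^{i\xi x}$) and its convolution kernel are denoted by the same letter.

A symbol belongs to $S^m$ if $|\partial_k^jT(k)|\le C_j\jb k^{m-j}$ for all $j$. Its kernel is then smooth away from the origin and, for every $i\ge0$,
\begin{equation}\label{CZ}
|\partial_s^jT(s)|\le C|s|^{-1-m-j}\jb s^{-i}\qquad\text{if }m+j>-1,
\end{equation}
where $C$ depends only on $m,i,j$ and the constants in the symbol bounds (see \cite[Ch.~VI, \S4]{Stein}). In particular, if $m<0$, the kernel is integrable and has finite absolute moments of all orders.

We shall use the Schauder-Tychonoff theorem: a continuous self-map of a nonempty compact convex subset of a locally convex space has a fixed point. Closed balls of $L^\infty(0,+\infty)$ are compact and metrizable for the weak-$*$ topology. Bounded measurable functions are always represented by bounded Borel functions, so that their convolutions with finite measures are defined at every point.

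\section{A closed equation for the front}\label{sect-3}

\subsection{The integral equation}
The fundamental solution of $-(\partial_x^2+\partial_z^2+\partial_z)$ is $G(x,z)=\frac1{2\pi}e^{-z/2}{\rm K}_0(|(x,z)|/2)$, where ${\rm K}_0$ is the modified Bessel function. As in \cite{NG}, we look for
\begin{equation}\label{pot}
u(x,z)=\int_\R G(x-x',z-\zeta(x'))\,dx'.
\end{equation}
With $p=-\zeta'$, the trace of $u$ on the front is
\[
I[p](x)=\int_\R\Gamma(y,S(x,y))\,dy,
\]
where
\[
S(x,y)=\int_0^1p(x+\tau y)\,d\tau,\qquad \Gamma(y,S)=\frac1{2\pi}e^{-yS/2}\,{\rm K}_0\Big(\frac{|y|\jb S}2\Big).
\]
Condition \eqref{S2} becomes
\begin{equation}\label{front}
F:=I[p]-1+\e+d\jb p^{-3}w=0,\qquad w=p'.
\end{equation}
In this notation Ivantsov's solution is the identity (see \cite{PP})
\begin{equation}\label{Iv2}
I[p]\equiv\Delta\quad\text{if }p'\equiv1/(2P)\text{ and \eqref{Iv} holds.}
\end{equation}

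\begin{lemma}\label{lem-ker}
Let $\lambda\ge1$ and $-S\sgn y\le2\lambda$. Assume that $\jb S\ge\lambda/2$ or $|y|\ge\lambda/2$. Then, for $j\ge0$,
\[
|\partial_S^j\Gamma(y,S)|\le C_j\lambda^{-j-1}\gamma(y/\lambda),\qquad\gamma(\sigma):=|\sigma|^{-1/2}e^{-|\sigma|/48}.
\]
\end{lemma}

\begin{proof}
Put $S\sgn y=\sinh\tau$ and $t=\frac12|y|\cosh\tau$. Then $2\pi\Gamma=\exp(-\frac12|y|e^\tau)\,e^t{\rm K}_0(t)$. Since $|(t\partial_t)^j(e^t{\rm K}_0(t))|\le C_jt^{-1/2}$, we get
\[
|\partial_S^j\Gamma|\le C_j\jb S^{-j-1/2}|y|^{-1/2}\exp(-\tfrac14|y|e^\tau).
\]
We have $e^\tau\ge1/(2\jb S)$ and $e^\tau\ge1/(6\lambda)$. Hence the last factor is at most $e^{-|y|/(16\jb S)}e^{-|y|/(48\lambda)}$. In either of the two cases, $\jb S^{-j-1/2}e^{-|y|/(16\jb S)}\le C_j\lambda^{-j-1/2}$.
\end{proof}

We call a Lipschitz function $p$, with $|p'|\le1$, \emph{admissible} in two cases: if it is affine and nondecreasing; or if it is odd and, for some $\ell$, bounded by $1$ on $[-\ell,\ell]$ and increasing on $[\ell,+\infty)$. In both cases
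\begin{equation}\label{adm}
-S(x,y)\sgn y\le\jb{p(x)},\qquad|S(x,y)-p(x)|\le|y|/2.
\end{equation}
Lemma \ref{lem-ker} then applies with $\lambda=\jb{p(x)}$. It gives $0<I[p]\le C$ with an absolute constant.

\begin{proposition}\label{prop-class}
Let $d>0$ and let $p$ be odd and admissible. Assume that $F=0$ a.e.\ and that $w$ has a positive limit at infinity. Then $\zeta$ is smooth and \eqref{pot} is a bounded classical solution of \eqref{S1}-\eqref{S4}.
\end{proposition}

\begin{proof}
If the derivatives of $p$ up to order $j$ are polynomially bounded, so are those of $I[p]$, by Lemma \ref{lem-ker}. By \eqref{front} the same holds for $w$. Hence $p$ is smooth.

Let $u_R$ be the potential of the arc $|x'|<R$. It tends to $0$ at infinity, so the maximum principle gives $0<u_R\le\sup I[p]$. The function $\chi=|(x,z)|+z$ is bounded on the front, and $\erfc\sqrt{\chi/2}$ solves \eqref{S1} where $\chi>0$. A second comparison gives $u_R\le C\erfc\sqrt{\chi/2}$, uniformly in $R$. Letting $R\to+\infty$ we obtain the boundedness of $u$, \eqref{S1} and \eqref{S4}. The function $u-u_R$ solves \eqref{S1} in the whole strip $|x|<R$. Thus the regularity up to the front and \eqref{S3} follow from the usual properties of a single layer potential with density $n_z$.
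\end{proof}

\subsection{The symbols}
Let $X_b(\xi)=\sqrt{1+4\xi^2+4ib\xi}$, with positive real part. The Fourier transform of ${\rm K}_0$ gives $\int\Gamma(y,b)e^{i\xi y}dy=1/X_b(\xi)$. In particular,
\begin{equation}\label{mom}
\int_\R\Gamma(y,b)\,dy=1,\qquad\int_\R y^2\Gamma(y,b)\,dy=4+12b^2.
\end{equation}
Hence $\int\Gamma_S(y,b)dy=0$, and the linear part of $I$ at the constant slope $b$ is
\begin{equation}\label{Ab}
\int_\R\Gamma_S(y,b)(S-b)\,dy=\int_\R y\,\Gamma_S(y,b)\int_0^1(1-\tau)w(x+\tau y)\,d\tau\,dy=:-A_bw(x).
\end{equation}
The operator $A_b$ has an integrable kernel, with norm bounded uniformly in $b$. Since $\partial_bX_b^{-1}=-2i\xi X_b^{-3}$, its symbol is
\begin{equation}\label{symb}
A_b(\xi)=\frac2{\xi^2}\int_0^\xi\frac{\xi'\,d\xi'}{X_b(\xi')^3}=\frac2{X_b(1+X_b+2ib\xi)}.
\end{equation}
For every $b\in\R$ we can now write
\begin{equation}\label{split}
F=L_bw+\e+Q_b,
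\end{equation}
where
\begin{gather*}
L_b=d\jb b^{-3}-A_b,\qquad Q_b=R_b[p]+d(\jb p^{-3}-\jb b^{-3})w,\\
R_b[p]=I[p]-1+A_bw=\int_\R\big\{\Gamma(y,S)-\Gamma(y,b)-\Gamma_S(y,b)(S-b)\big\}dy.
\end{gather*}

For small slopes we need the multipliers
\[
\beta=\frac{2}{3(X_0+1)(X_0+2)},\qquad K=1+\beta,\qquad J=(1+3\xi^2K)^{-1}\in S^{-2}.
\]

\begin{proposition}\label{prop-small}
The following properties hold.
\begin{enumerate}[\rm (i)]
\item The kernel of $\beta$ is positive and has mass $1/9$.
\item $1-A_0=-3\partial_x^2J$ and $K(1-A_0)=1-J$.
\item For $|b|\le1$, each absolute moment of the kernel of $A_0-A_b$ is $O(|b|)$. Its symbol is $4ib\xi+O(|b|\xi^2)$. In particular it acts as $4b\partial_x$ on affine functions.
\end{enumerate}
\end{proposition}

\begin{proof}
(i). We have $(X_0+a)^{-1}=\int_0^\infty e^{-at}e^{-tX_0}dt$, and $e^{-tX_0}$ is a positive superposition of Gaussians. Moreover $\beta(0)=1/9$.

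(ii). Using $4\xi^2=X_0^2-1$ we find
\[
1+3\xi^2K=\frac{3X_0(X_0+1)^2}{4(X_0+2)},\qquad1-A_0=\frac{(X_0+2)(X_0-1)}{X_0(X_0+1)}.
\]
The product is $3\xi^2$, and both identities follow.

(iii). The bound on the moments follows from \eqref{Ab} and Lemma \ref{lem-ker} with $\lambda=1$. By \eqref{symb}, $A_b(0)=1$ and $A_b'(0)=-4ib$.
\end{proof}

We turn to slopes $b\ge p_*$, where $p_*\in(0,1)$ is fixed. Constants which may depend on $p_*$ are denoted by $C_*$, $c_*$. We put $\lambda=\jb b$ and use the variables $s=x/\lambda$ and $k=\lambda\xi$.

\begin{proposition}\label{prop-large}
Let $b\ge p_*$ and $\frac12\le d\le1$. Then $L_b$ does not vanish on $\R$. Setting $E_b=1/L_b$, the following properties hold in the variables $s,k$, uniformly in $b$ and $d$.
\begin{enumerate}[\rm (i)]
\item $A_b\in S^{-3/2}$ and $E_b\in S^{3/2}$. Further, $\lambda L_b\,\partial_{b'}E_{b'}\in S^0$, uniformly for $b'\ge p_*$ with $|b'-b|\le\lambda/2$.
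\item $E_b=\lambda^3/d+E_b^\circ$, where $E_b^\circ$ has an integrable kernel and
\[
|E_b^\circ(s)|\le C_{*,i}\min(\lambda^5,|s|^{-5/2})\jb s^{-i},\qquad i\ge0.
\]
In the variable $x$, this kernel is a smooth function of $(b,d)$ with values in $L^1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By conjugation we may take $k>0$. Put $Y=1+X_b+2ibk/\lambda$, so that $A_b=2/(X_bY)$. With constants depending on $p_*$,
\[
|X_b|^2\asymp\jb k+k^2/\lambda^2,\qquad|Y|\asymp\jb k,\qquad|A_b|\asymp\jb k^{-3/2}\jb{k/\lambda^2}^{-1/2}.
\]
Moreover $0<\arg X_b<\pi/4$ and $c_*\min(1,k)\le\arg Y<\pi/2$. Hence $A_b$ stays outside a sector around the positive real axis, as long as $k$ stays away from $0$. Near $k=0$ we use $|L_b(0)|=1-d\lambda^{-3}\ge c_*$ and $|\partial_kA_b|\le C_*$. Therefore $|L_b|\asymp\lambda^{-3}+|A_b|$.

Differentiating $X_b$ and $Y$, with $\partial_b$ taken at fixed $\xi$, we find
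\[
|\partial_k^jA_b|+|\partial_k^j(\lambda\partial_bA_b)|\le C_{*,j}|A_b|\jb k^{-j}.
\]
This proves (i). Next, $E_b^\circ=\lambda^3A_bE_b/d$ is $O(\lambda^3)$ for $k\le\lambda^2$ and $O(\lambda^7k^{-2})$ for $k\ge\lambda^2$. So its kernel is $O(\lambda^5)$, and the other bound in (ii) is \eqref{CZ}. Finally, $E_b^\circ$ depends smoothly on $(b,d)$ in $H^1(d\xi)$.
\end{proof}

The action of $E_b$ on affine functions is given by $E_b(0)$ and $\partial_kE_b(0)$, which are bounded. Hence, for fixed $i$, property (ii) gives
\begin{equation}\label{E1}
|(E_bh)(0)|\le C_*\Big(|h(0)|+|h'(0)|+\sup_s\frac{|h(s)-h(0)-sh'(0)|}{|s|^{7/4}\jb s^i}\Big).
\end{equation}
It also gives $\int_{-1}^1|sE_b^\circ(s)|ds\le C_*\lambda$. So, if $h(0)=0$,
\begin{equation}\label{E2}
|(E_bh)(0)|\le C_*\Big(\lambda\sup_{|s|\le1}\frac{|h(s)|}{|s|}+\int_{|s|>1}|h(s)|\jb s^{-i}ds\Big).
\end{equation}

\section{Analysis of the local equation}\label{sect-4}

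Equation \eqref{ode} is invariant under $p(x)\mapsto-p(-x)$ and under the scaling
\begin{equation}\label{scal}
(x,p,\mu,\e)\mapsto(x/\tau,\tau p,\tau^2\mu,\tau^4\e),\qquad\tau>0.
\end{equation}
We set $\nu=\mu/\sqrt\e$. We mostly integrate in the direction of $t=-x$, and a dot denotes $d/dt$.

\subsection{The slow trajectory}
In this subsection $\e>0$ and $\nu\ge1$, so that $\delta:=\e/g(p)^2\le1$. A function $f$, defined on an interval of $[0,+\infty)$, is called a \emph{slow graph} if
\begin{equation}\label{slow}
f\ge\delta g/C_0,\qquad|f^{(j)}|\le C_0\,\delta g^{1-j/2},\quad j=0,1,2.
\end{equation}
Its residual is $\varrho=\e-gf+3f^2+4pff'-3f(ff')'$. The curve $w=f(p)$ is a trajectory of \eqref{ode} exactly when $\varrho=0$.

For later use we consider the forced system
\begin{equation}\label{forced}
p'=W+q,\qquad3W''=\NN(p,W,W')+r,
\end{equation}
with bounded measurable $q$ and $r$. The distance to the graph is measured by the scale-invariant complex number
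\[
Z=\frac{\sqrt g}\e\Big\{f'(p)W-W'+\Big(\frac{2p}3+i\Omega\Big)(W-f(p))\Big\},\qquad\Omega=\frac13\sqrt{3\mu+\frac{p^2}2}.
\]
We also put $\Phi(p_1,p_2)=\e^{-1}\int_{p_1}^{p_2}pg\,dp$.

\begin{lemma}\label{lem-tube}
There are $Z_0,c,C>0$, depending only on $C_0$, with the following property. On an interval where a solution of \eqref{forced} satisfies $|Z|\le Z_0$ and $|q|\le Z_0\delta g$, we have $p'\asymp W\asymp\e/g$ and $|W'|\le C\e/\sqrt g$. Moreover, for $p_1<p_2$,
\begin{equation}\label{tube}
|Z(p_1)|\le Ce^{-c\Phi(p_1,p_2)}|Z(p_2)|+C\int_{p_1}^{p_2}e^{-c\Phi(p_1,p)}\big(|\varrho|+|r|+\delta g|q|\big)\frac{g^{3/2}}{\e^2}dp.
\end{equation}
If $\varrho=r=q=0$ and $Z(p_2)\ne0$, then
\begin{equation}\label{rot}
|Z(p_1)|\ge ce^{-C\Phi(p_1,p_2)}|Z(p_2)|,\qquad\arg Z(p_1)-\arg Z(p_2)\ge c\,\Phi(p_1,p_2)-C.
\end{equation}
\end{lemma}

\begin{proof}
Since $\Omega\asymp\sqrt g$, the first assertions follow from the definition of $Z$. If $q=r=0$, the difference $\chi=W-f(p)$ satisfies
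\begin{equation}\label{chi}
3\ddot\chi+(4p-3f')\dot\chi+\big\{g+3f'^2-4pf'+3(f''-1)(2f+\chi)\big\}\chi=\varrho,
\end{equation}
and $\e g^{-1/2}Z=\dot\chi+(\frac23p+i\Omega)\chi$. Note that $\frac49p^2+\Omega^2=g/3$. The forcing adds $r/3$ to $\ddot W$ and $-q$ to $\dot p$, and $\partial_pZ=O(g^{-1/2})$ at fixed $(W,W')$. Hence
\[
\dot Z=\Big(-\frac{2p}3+i\Omega+O(\delta\sqrt g)\Big)Z+\frac{\sqrt g}\e\,O\big(|\varrho|+|r|+\delta g|q|\big).
\]
We take $p$ as variable, with $-\dot p\asymp\e/g$. The term $O(\delta\sqrt g)$ contributes $O(\int g^{-1/2}dp)$ to the exponent. For any $k\ge1$ we have $pg^{3/2}\ge k\e$ when $p\ge k\sqrt\mu$. Consequently
\[
\int_{p_1}^{p_2}g^{-1/2}dp\le k+\Phi(p_1,p_2)/k.
\]
Taking $k$ large, we obtain \eqref{tube} and \eqref{rot}.
\end{proof}

\begin{proposition}\label{prop-slow}
For $\nu\ge1$ there is a slow graph $f$ on $[0,+\infty)$ with $\varrho=0$ and $f=\delta g(1+O(\delta))$, all constants being absolute. It depends continuously on $(\mu,\e)$ in $C^1_{\rm loc}$. The mismatch
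\[
D(\nu):=2\sqrt\mu\,f(0)f'(0)/\e
\]
depends only on $\nu$, and satisfies $|D(\nu)|\le Ce^{-c\nu^2}$ and $D(1)\ne0$.
\end{proposition}

\begin{proof}
{\em Step 1.} We use an optimal truncation, as in \cite{Neishtadt}. Define even rational functions by $f_0=0$ and
\[
gf_{j+1}=\e+3f_j^2+4pf_jf_j'-3f_j(f_jf_j')'.
\]
The residual of $f_n$ is $\varrho_n=g(f_{n+1}-f_n)$. Let $n\ge3$. We claim that there is an absolute constant $C_1$ such that, wherever $C_1n\delta\le\frac12$, the function $f_n$ satisfies \eqref{slow} and
\begin{equation}\label{gev}
f_n=\delta g(1+O(\delta)),\qquad|\varrho_n|\le2\e(C_1n\delta)^n.
\end{equation}
By \eqref{scal} we may assume that $g=1$ at the point considered, so that $\e=\delta$. On the complex disc of radius $\frac18$ around this point, $|g|\ge\frac12$. Let $\mathcal B_j$ be the concentric disc of radius $\frac18-\frac j{16n}$. If $|f_j|,|f_{j-1}|\le4\delta$ on $\mathcal B_j$, Cauchy's inequalities give
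\[
\sup_{\mathcal B_{j+1}}|f_{j+1}-f_j|\le C(n\delta+n^2\delta^2)\sup_{\mathcal B_j}|f_j-f_{j-1}|.
\]
By induction, $|f_{j+1}-f_j|\le2\delta(C_1n\delta)^j$ and $|f_{j+1}|\le4\delta$ on $\mathcal B_{j+1}$, for $j\le n$. All these discs have radius at least $\frac1{24}$. Cauchy's inequalities at the centre and the recursion now yield the claim.

{\em Step 2.} We take $n=3$ and work where $\delta\le\delta_0$, with $\delta_0$ small. Consider the solution of \eqref{ode} with $Z=0$ at $p=p_2$. By \eqref{tube} it continues to smaller $p$ throughout this region, and
\[
|Z(p_1)|\le C\int_{p_1}^\infty\delta^2g^{-1/2}dp\le C\delta(p_1)^2.
\]
Letting $p_2\to+\infty$ along a sequence, we obtain a trajectory $w=f(p)$. The last bound and \eqref{chi} show that the $j$-th time derivative of $\chi=f-f_3$ is $O(\delta^3g^{1+j/2})$ for $j\le2$. Since $w\asymp\delta g$ and $\dot w=O(\delta^2g^{3/2})$, we get $d\chi/dp=O(\delta^2\sqrt g)$ and $d^2\chi/dp^2=O(\delta)$. Thus $f$ satisfies \eqref{slow}.

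Now apply \eqref{tube} to $f$ itself and let $p_2\to+\infty$. This shows that $f$ is the only trajectory on which $w\sim\delta g$ and $w'=o(\delta g^{3/2})$ as $p\to+\infty$. Uniqueness and the uniform bounds give the continuity in $(\mu,\e)$ and the compatibility with \eqref{scal}.

{\em Step 3.} If $\nu^{-2}\le\delta_0$, then $f$ is already defined on $[0,+\infty)$. Otherwise we scale to $\e=1$, so that $\mu$ lies in a compact set. The function $\mathscr E=\frac32(ff')^2-f^3+\frac12gf^2-f$ tends to $0$ at infinity, and
\[
d\mathscr E/dp=4pff'^2+\tfrac32pf^2>0\qquad\text{while }p,f>0.
\]
As $p$ decreases from a fixed large value, we thus have $\mathscr E\le-c<0$. This gives $f^3+f\ge c$ and $\frac32f'^2\le f+1/f$. Therefore $f$ extends to $p=0$ and stays positive. The required bounds follow by compactness.

{\em Step 4.} For large $\nu$ we take $n=\lfloor\nu^2/(2C_1)\rfloor$. Since $\delta\le\nu^{-2}$, \eqref{gev} gives $|\varrho_n|\le C\e e^{-c\nu^2}\delta^2$ on $[0,+\infty)$. The construction of Step 2 produces a trajectory with $|Z|\le Ce^{-c\nu^2}\delta$, where $Z$ is now relative to $f_n$. By uniqueness this trajectory is $f$. As $f_n'(0)=0$, we have $D=-2\,{\rm Re}\,Z(0)$, and the bound on $D$ follows.

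{\em Step 5.} Let $\mu=\e=1$ and suppose that $f'(0)=0$. Then $\phi=f'/p$ is smooth up to $p=0$, and the equation $\varrho=0$ reads
\[
3pf\phi'=f^{-1}-1+3f(1-\phi)-p^2\big(3\phi^2-4\phi+\tfrac32\big).
\]
At $p=0$ we get $3f\phi=3f+f^{-1}-1>2f$, so $\phi(0)>\frac23$. At a first point where $\phi=\frac23$ we would have $f>p^2/3$, and hence
\[
3pf\phi'=f^{-1}-1+f-p^2/6>f^{-1}-1+f/2>0.
\]
This is impossible. So $f$ is increasing, which contradicts $f\to0$.
\end{proof}

From now on $f$ is the graph of Proposition \ref{prop-slow}, and $Z$ is relative to it.

\subsection{Shooting from the groove}
We need the following fact, which is proved in the Appendix.

\begin{lemma}\label{lem-groove}
Let $\e=0$ and $\mu\ge0$. The solution of \eqref{ode} with $(p,w,w')=(0,-1,0)$ at $t=0$ exists for all $t\ge0$ and converges to $(\theta(\mu),0,0)$, with $\theta(\mu)>0$. Moreover $\theta(\mu)^2/\mu\to0$ as $\mu\to+\infty$.
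\end{lemma}

The next result provides odd solutions of \eqref{ode} which join the slow trajectory. It is stated in a form which is stable under perturbations. Let $\Sigma=[-1,1]^2$.

\begin{theorem}\label{thm-shoot}
For any $\bar a>0$ there are continuous functions $\nu\ge1$, $a\ge\bar a$ and $x_1>0$ of $\alpha\in\Sigma$ with the following properties.
\begin{enumerate}[\rm (i)]
\item For $\e=1$ and $\mu=\nu(\alpha)$, the solution of \eqref{ode} with $(p,w,w')(0)=(0,-a(\alpha),0)$ exists up to $x_1(\alpha)$, and $p(x_1)=0<w(x_1)$.
\item Let $\mathbf j_0(\alpha)=(w(x_1)-f(0),\,w'(x_1)-f(0)f'(0))$. There is a continuous $\R^2$-valued map $\Xi(\alpha,\mathbf j)$, defined near the graph of $\mathbf j_0$, which can vanish only where $\mathbf j=0$ and satisfies
\[
\pm\Xi_i(\alpha,\mathbf j_0(\alpha))>0\quad\text{when }\alpha_i=\pm1,\qquad i=1,2.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
{\em Step 1.} We follow for $t\ge0$ the solution with data $(0,-1,0)$. The parameters lie in
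\[
\mathcal D=\{(\mu,\e):\ 0<\e\le\e_0,\ \sqrt\e\le\mu\le\mu_0\},
\]
where $\mu_0$ is large and then $\e_0$ is small. Let $\hat Z=\e g^{-1/2}Z$. This also makes sense for $\e=0$, with $f=0$. When $p$ lies in a compact subset of $(0,+\infty)$ and $|\hat Z|\le1$, \eqref{chi} gives
\begin{equation}\label{hatZ}
\frac{d\hat Z}{dt}=\Big(-\frac{2p}3+i\Omega+O(\e+|\hat Z|)\Big)\hat Z,\qquad\dot p=O(\e+|\hat Z|).
\end{equation}
For $\e=0$ it follows that, once $\hat Z$ is small, it decays exponentially and $p$ moves by $O(|\hat Z|)$. Hence $\theta$ is continuous, and the convergence in Lemma \ref{lem-groove} is uniform for $\mu\in[0,\mu_0]$. Moreover $\hat Z\ne0$, since the solution is not an equilibrium.

Fix a large time $T$. If $\e_0$ is small, $\hat Z(T)$ is uniformly close on $\mathcal D$ to its value for $\e=0$. It therefore has a bounded continuous argument on $\mathcal D$. By \eqref{hatZ}, after time $T$ the modulus of $\hat Z$ decreases exponentially and its argument increases, until $|\hat Z|=\e^2$. This takes a time $O(|\log\e|)$. At that moment $p=p_2\in[\theta(\mu)/2,2\theta(\mu)]$ and $|Z|\asymp\e$.

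From there on Lemma \ref{lem-tube} applies. The solution reaches $p=0$, with $w>0$, at some time $T_1$. The time $T_1$, the value $Z_1=Z|_{t=T_1}\ne0$, and its argument $\Theta$, continued along the orbit, are continuous on $\mathcal D$. With constants depending on $\mu_0$,
\begin{equation}\label{Z1}
|Z_1|\le C\e,\qquad\Theta\ge c/\e-C.
\end{equation}

{\em Step 2.} Let $\mu=\mu_0$ and $\theta=\theta(\mu_0)$. Since $\theta^2\le\mu_0$, we have $\Phi(0,p_2)\le8\mu_0\theta^2/\e$. By \eqref{rot} and Proposition \ref{prop-slow},
\[
|Z_1|\ge c(\mu_0)\,\e\,e^{-C\mu_0\theta^2/\e},\qquad|D(\nu)|\le Ce^{-c\mu_0^2/\e},
\]
and the constants in the exponents are absolute. By Lemma \ref{lem-groove} we can choose $\mu_0$, and then $\e_0$, so that $|Z_1|>|D|$ on the side $\mu=\mu_0$. By \eqref{Z1} we may also assume that $|Z_1|<|D(1)|$ on the side $\mu=\sqrt\e$, and that $\e_0^{-1/2}\ge\bar a$.

Let $\varsigma=\sgn D(1)$. Choose $\Theta_0$ larger than $\max_{\e=\e_0}\Theta$, with $e^{i\Theta_0}=\varsigma$. By \eqref{Z1} there is $\e_1<\e_0$ such that $\Theta>\Theta_0$ for $\e=\e_1$. We identify $\mathcal D\cap\{\e\ge\e_1\}$ with $\Sigma$. The sides $\alpha_1=-1,1$ are $\e=\e_0,\e_1$, and the sides $\alpha_2=-1,1$ are $\mu=\sqrt\e,\mu_0$.

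{\em Step 3.} We rescale to $\e=1$. Since the solution is odd, we obtain (i) with $a=\e^{-1/2}$ and $x_1=\e^{1/4}T_1$. In the new variables, put
\[
Z^\sharp(\alpha,\mathbf j)=D(\nu)+\sqrt\nu\,\big\{j_2+(f'(0)+i\Omega(0))j_1\big\}.
\]
As $w'(-x_1)=-w'(x_1)$, we have $Z^\sharp(\alpha,\mathbf j_0(\alpha))=Z_1$. Define
\[
\Xi=\big(\arg Z^\sharp-\Theta_0,\ |Z^\sharp|-\varsigma D(\nu)\big),
\]
using the branch of the argument close to $\Theta$. The sign conditions were arranged in Step 2. If $\Xi=0$, then $Z^\sharp=D(\nu)$, and so $\mathbf j=0$.
\end{proof}

\section{Rigorous construction of the needle crystals}\label{sect-5}

We fix $\nu,a,x_1,\Xi$ as in Theorem \ref{thm-shoot}, and set $p_*=\eta^4$. We first take $\eta$ small, and then $\e$ small in terms of $\eta$. Constants $C$ may depend on the fixed data, but not on $\eta$ or $\e$. Constants $C_*$ may also depend on $\eta$. We write $L_*,E_*,Q_*$ when $b=p_*$.

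\subsection{Profiles and remainders}
The unknowns are the parameter $\alpha$ and the errors in the approximate equations. Let $\mathscr X$ be the set of all $\mathbf x=(\alpha,\mathbf c,q_1,r_1,q_2,r_2,v)$ in $\Sigma\times\R^2\times L^\infty(0,+\infty)^5$ such that
\[
|c_i|\le\e^{3/2},\qquad|q_i|\le\e/\eta,\qquad|r_i|\le\eta^2\e,\qquad|v|\le\e^{3/2}.
\]
This set is convex and weak-$*$ compact. Given $\mathbf x\in\mathscr X$, put
\[
\mu=\nu(\alpha)\sqrt\e,\qquad d=1-\mu,\qquad\bar w(b)=\frac\e{1-d\jb b^{-3}},\qquad w_*=\bar w(p_*).
\]
Note that $L_b\bar w(b)=-\e$. We build a slope $p$ in three pieces.

\emph{The groove.} We solve \eqref{forced} with $(q,r)=(q_1,r_1)(x)$ and $(p,W,W')(0)=(0,-a(\alpha)\sqrt\e,0)$. We stop at the zero $x_{\rm tip}$ of $p$ for which $\e^{1/4}x_{\rm tip}$ is close to $x_1(\alpha)$.

\emph{The shoulder.} We solve \eqref{forced} backwards from a point $\ell$, with $(q,r)=(q_2,r_2)(\ell-x)$ and $(p,W,W')(\ell)=(p_*,w_*+c_1,c_2)$, until $p=0$. We choose $\ell$ so that this happens at $x_{\rm tip}$.

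\emph{The flank.} For $x\ge\ell$ we solve $p'=\bar w(p)+v(x-\ell)$ with $p(\ell)=p_*$.

Finally, we extend $p$ as an odd function and $W,q,r$ as even functions. Thus $w=p'=W+q$ on $[-\ell,\ell]$. The functions $W$ and $W'$ may jump at $x_{\rm tip}$. We denote by $\mathbf j(\mathbf x)$ the left limit minus the right limit of $(\e^{-1/2}W,\e^{-3/4}W')$ at that point.

\begin{lemma}\label{lem-prof}
The slope $p$ is well defined and admissible, and $\mathbf j(\mathbf x)=\mathbf j_0(\alpha)+O(\eta^2)$. On $[-\ell,\ell]$,
\begin{equation}\label{inb}
|p|\le p_*,\qquad|W|\le C\e/g,\qquad|W'|\le C\e/\sqrt g,\qquad|W''|\le C\e,
\end{equation}
the derivatives being taken on each piece. Moreover $|w|\le C\sqrt\e$ on $\R$ and $w\ge c\e$ on $(x_{\rm tip},+\infty)$. If $x_0\ge\ell$ and $\lambda=\jb{p(x_0)}$, then
\begin{equation}\label{outb}
|w(x_0+\lambda s)|\le C_*\e\jb s,\qquad s\in\R.
\end{equation}
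\end{lemma}

\begin{proof}
After rescaling to $\e=1$, the forcing in the groove is $O(\eta^2)$. By Gronwall's lemma the solution is $O(\eta^2)$-close to the one in Theorem \ref{thm-shoot}, which crosses $p=0$ transversally at $x_1$.

On the shoulder, $Z(p_*)=O(p_*^2)$, $|q|\le C\eta^7\delta g$ and $\delta g|q|\le\eta^2\e$. Furthermore,
\[
\int_{p_1}^\infty e^{-c\Phi(p_1,p)}g^{3/2}\e^{-1}dp\le C,
\]
because $\nu$ is bounded and $g^{3/2}\le Cpg$ for $p\ge\sqrt\mu$. Hence \eqref{tube} gives $|Z|\le C\eta^2$ down to $p=0$. On the flank, $\e/2\le w\le C_*\e$. These facts prove everything except \eqref{outb}.

Where $|p|\ge p_*/2$ we have $|w|\le C_*\e$. Consequently, the points where $|p|<p_*/2$ correspond to $|s|\ge c_*/\e$, and \eqref{outb} follows.
\end{proof}

\subsection{A priori estimates}
We begin with the flank. Let $x_0\ge\ell$, $b=p(x_0)$, $\lambda=\jb b$ and $x=x_0+\lambda s$. Let $s_1=c/\sqrt\e$, with $c$ small. We compare $p$ with $\tilde p=b+\tilde w(x-x_0)$, where $\tilde w\in[0,2\e]$ is a constant, and we put
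\[
M=\Big(\int_\R|w-\tilde w|^4\jb s^{-8}ds\Big)^{1/4},\qquad R(s)=R_b[p]-R_b[\tilde p].
\]

\begin{lemma}\label{lem-out}
We have $|R(s)|\le C_*\e M\jb s^5$ for $|s|\le s_1$. Moreover,
\[
|R'(0)|\le C_*\e M,\qquad|R'(s)-R'(0)|\le C_*\e M|s|^{3/4}\quad\text{for }|s|\le1.
\]
\end{lemma}

\begin{proof}
Let $\hat p(s)=(p-b)/\lambda$, so that $\hat p'=w$ and $\hat p(0)=0$. Put
\[
m(s,\sigma)=\int_0^1\hat p(s+\tau\sigma)\,d\tau,\qquad\hat\Gamma(\sigma,m)=\lambda\Gamma(\lambda\sigma,b+\lambda m).
\]
Define $\tilde m$ from $\tilde p$ in the same way, and let $\bar m=m-\tilde m$. For $|s|\le s_1$, both $p(x)$ and $\tilde p(x)$ are within $\lambda/4$ of $b$. By \eqref{adm} and Lemma \ref{lem-ker}, $|\partial_m^j\hat\Gamma|\le C_j\gamma(\sigma)$ on the convex hull of $0,m,\tilde m$.

In this proof $\lesssim$ allows a factor $C_*$ times a power of $\jb\sigma$, which is harmless against $\gamma$. By \eqref{outb} and H\"older's inequality, $|m|+|\tilde m|\lesssim\e\jb s^2$ and $|\bar m|\lesssim M\jb s^3$. Since $|R|\le C\int\gamma\,(|m|+|\tilde m|)|\bar m|\,d\sigma$, the first estimate follows.

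Let now $|s|\le1$, and denote by $[\,\cdot\,]$ the increment between $0$ and $s$. From $m_s=(\hat p(s+\sigma)-\hat p(s))/\sigma$ we get
\[
|m(0,\sigma)|\lesssim\e|\sigma|,\qquad|m_s|\lesssim\e,\qquad|[m_s]|\lesssim\e|s|/|\sigma|,
\]
and the same bounds hold for $\tilde m$. Similarly, by H\"older's inequality,
\begin{gather*}
|\bar m(0,\sigma)|\lesssim M|\sigma|^{3/4},\qquad|[\bar m]|\lesssim M|s|^{3/4},\\
|\bar m_s|\lesssim M|\sigma|^{-1/4},\qquad|[\bar m_s]|\lesssim M|s|^{3/4}/|\sigma|.
\end{gather*}
Write $\hat\Gamma_m(\sigma,m)-\hat\Gamma_m(\sigma,\tilde m)=h\bar m$ and $\hat\Gamma_m(\sigma,\tilde m)-\hat\Gamma_m(\sigma,0)=\tilde h\tilde m$, where $h,\tilde h$ are averages of $\hat\Gamma_{mm}$. These averages and their $s$-derivatives are $\lesssim\gamma$. We have
\[
R'(s)=\int_\R(h\bar m\,m_s+\tilde h\tilde m\,\bar m_s)\,d\sigma.
\]
At $s=0$ the integrand is $\lesssim\e M\gamma$. Its increment equals
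\[
[h\bar m]\,m_s+(h\bar m)|_{s=0}[m_s]+[\tilde h\tilde m]\,\bar m_s+(\tilde h\tilde m)|_{s=0}[\bar m_s],
\]
which is $\lesssim\e M|s|^{3/4}|\sigma|^{-1/4}\gamma$. This is integrable in $\sigma$.
\end{proof}

Let us take $\tilde w=0$. Then $R=R_b[p]$, and $M\le C_*\e$ by \eqref{outb}. For $|s|\ge s_1$ we simply use $|R_b[p]|\le C\le C\e^2s^4$. The other term of $Q_b$ is bounded by $C|\hat p||w|$, and by $C\lambda^{-3}|\hat p||w|$ when $|s|\le1$. Hence Lemma \ref{lem-out}, \eqref{E1} and \eqref{E2} give
\begin{equation}\label{Qest}
|Q_b(x_0+\lambda s)|\le C_*\e^2\jb s^5,\qquad|(E_bQ_b)(x_0)|\le C_*\e^2,
\end{equation}
uniformly for $x_0\ge\ell$.

On $[-\ell,\ell]$ the relevant quantity is
\[
N:=F-(1-A_0)w=\e+R_0[p]+\varkappa w,\qquad\varkappa:=d\jb p^{-3}-1.
\]
The next lemma is the rigorous form of the reduction to \eqref{ode}.

\begin{lemma}\label{lem-in}
If $\mathbf j(\mathbf x)=0$, then $|N-\NN(p,W,W')|\le C\eta^3\e$ and $|KN|\le C\e$ on $[-\ell,\ell]$.
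\end{lemma}

\begin{proof}
Now $W\in C^{1,1}([-\ell,\ell])$. For $x>\ell$, both $w(x)$ and $W(\ell)+(x-\ell)W'(\ell)$ equal $w_*+O(\e^{3/2}\jb{x-\ell})$. Together with \eqref{inb}, this gives
\begin{equation}\label{tay}
|w(x+y)-W(x)-yW'(x)|\le C\e\eta^{-1}\jb y^2,\qquad|x|\le\ell,\ y\in\R.
\end{equation}
Fix $|x|\le\ell$, and let $b=p(x)$ and $\omega=\sqrt{g(b)}$. Then $\e^{1/4}\le\omega\le C\eta^4$. By \eqref{inb} and \eqref{tay}, $S-b=\frac12yW+O(\e\omega^{-1}\jb y^3)$. Taylor's formula, Lemma \ref{lem-ker} with $\lambda=1$, and \eqref{mom} yield
\[
R_b[p](x)=\frac{W^2}8\int_\R y^2\Gamma_{SS}(y,b)\,dy+O\Big(\frac{\e^2}{\omega^3}+\frac{\e^3}{\omega^6}\Big)=3W^2+O(\omega\e).
\]
By Proposition \ref{prop-small}(iii) and \eqref{tay},
\[
R_0[p](x)-R_b[p](x)=(A_0-A_b)w(x)=4bW'+O(\omega\e/\eta).
\]
Finally $\varkappa=-g+O(\omega^4)$, so $\varkappa w=-gW+O(\omega^2\e/\eta)$. This proves the first estimate. In particular $|N|\le C\e$ on $[-\ell,\ell]$.

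For $x>\ell$ we use \eqref{split} to write $N=(L_*-1+A_0)(w-w_*)+Q_*$. The kernel of $L_*-1+A_0$ has moments $O(p_*)$. Hence \eqref{tay} and \eqref{Qest} give $|N(x)|\le C\e\jb{x-\ell}^5$. Since $N$ is even and $K$ has finite moments, the second estimate follows.
\end{proof}

\subsection{Existence of the remainders}

\begin{proposition}\label{prop-fix}
There is $\mathbf x\in\mathscr X$ for which the bounded even function $F$ has the following properties.
\begin{enumerate}[\rm (a)]
\item $(E_{p(x)}F)(x)=0$ for a.e.\ $x>\ell$.
\item On $[-\ell,\ell]$, the function $U=KF$ is of class $C^{1,1}$ and $3U''=F$.
\item The function $Y=U+JE_*F$ satisfies $Y(\ell^-)=Y'(\ell^-)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\{h\}_\tau=\max(-\tau,\min(\tau,h))$. We define a map on $\mathscr X$ by
\begin{align*}
\alpha_i&\mapsto\{\alpha_i-\Xi_i(\alpha,\mathbf j(\mathbf x))\}_1,\\
\mathbf c&\mapsto-\big((JE_*Q_*)(\ell),\ (JE_*Q_*)'(\ell)\big),\\
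v(x-\ell)&\mapsto-(E_{p(x)}Q_{p(x)})(x),&&x>\ell,\\
q&\mapsto-\varkappa q-\{KN-\varkappa q\}_{\e/(2\eta)},&&0<x<\ell,\\
r&\mapsto\varkappa q+\{N-\varkappa q-\NN(p,W,W')\}_{\eta^2\e/2},&&0<x<\ell.
\end{align*}
The last two lines define the new $q_i,r_i$ on the groove and on the shoulder. We extend them by zero to the rest of $(0,+\infty)$. Since $|\varkappa|\le C\eta^8$ on $[0,\ell]$, and since $JE_*$ and $\partial_xJE_*$ have integrable kernels with finite moments, \eqref{Qest} shows that the map sends $\mathscr X$ into itself.

To check continuity, let a sequence converge in $\mathscr X$. The differential equations are affine in $q,r,v$. Hence $p$, and $W,W'$ on each piece, converge locally uniformly. The points $x_{\rm tip}$ and $\ell$ converge because the crossings are transversal, and $w$ converges weak-$*$. Therefore $I[p]$, and the convolutions of $w$, $N$ and $Q_b$ with the integrable kernels above, converge pointwise and boundedly. The function $N-\varkappa q=\e+R_0[p]+\varkappa W$ involves $q$ only through such terms. The same holds for $(E_bQ_b)(x)$ with $b=p(x)$, since there $Q_b(x)=R_b[p](x)$. So the new $v$ and all the truncated quantities converge a.e., while $\varkappa q$ converges weak-$*$.

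The Schauder-Tychonoff theorem provides a fixed point. By Lemma \ref{lem-prof}, the sign conditions of Theorem \ref{thm-shoot} hold with $\mathbf j(\mathbf x)$ in place of $\mathbf j_0(\alpha)$. They exclude $\alpha_i=\pm1$. Hence $\Xi=0$ and $\mathbf j(\mathbf x)=0$. By Lemma \ref{lem-in} the other truncations are then inactive, so that
\[
W=w+KN,\qquad3W''=N\qquad\text{on }[-\ell,\ell].
\]
By Proposition \ref{prop-small}(ii), $KF=w-Jw+KN=W-Jw$ on this interval. Thus $3U''=N+(1-A_0)w=F$, which is (b). By \eqref{split},
\[
E_bF=w-\bar w(b)+E_bQ_b,\qquad b\ge p_*.
\]
With $b=p(x)$, the equation for $v$ gives (a). With $b=p_*$ we obtain $Y=W-w_*+JE_*Q_*$ on $[-\ell,\ell]$, and the equation for $\mathbf c$ gives (c).
\end{proof}

\subsection{The fixed point solves the front equation}

\begin{proposition}\label{prop-zero}
If $\eta$, and then $\e$, are small enough, properties {\rm(a)-(c)} imply that $F=0$.
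\end{proposition}

\begin{proof}
For a given profile the three conditions are linear in $F$. We fix $\eta$ and suppose that, along a sequence $\e\to0$, they are satisfied by even functions with $\|F\|_\infty=1$.

{\em Step 1: the far flank.} Let $\Lambda\ge1$ and $x_0\ge\ell+5\Lambda$. We use $b$, $\lambda$ and $s$ as before. Since $\lambda\le2+C_*\e(x_0-\ell)$, for small $\e$ the window $|s|\le2\Lambda$ lies in the flank. On it, $|p-b|\le C_*\Lambda\e\lambda$. By (a), the bounded function $h=E_bF$ satisfies
\[
h(s)=-\int_b^{p}(\partial_{b'}E_{b'}F)(s)\,db'\qquad\text{for a.e. }|s|\le2\Lambda.
\]
By Proposition \ref{prop-large}, $\lambda\partial_{b'}E_{b'}=TE_b$, with $T$ bounded in $S^0$. Let $\psi\in C_c^\infty(-1,1)$ equal $1$ near $0$, and let $0<\tau\le1$. We split the kernel of $T$ into $T_1=\psi(s/\tau)T$ and $T_2=T-T_1$. The kernel $T_1$ is supported in $[-\tau,\tau]$, and its symbol is bounded uniformly in $\tau$. Since $E_b(1-\partial_s^2)^{-1}\in S^{-1/2}$, \eqref{CZ} gives
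\[
\|T_2E_b\|_{L^1}\le C_*\|(1-\partial_s^2)T_2\|_{L^1}\le C_*\tau^{-3}.
\]
Put $n(\rho)=\|h\|_{L^2(-\rho,\rho)}$. By Minkowski's inequality,
\[
n(\rho)\le C_{*,\Lambda}\,\e\,\big(n(\rho+\tau)+\tau^{-3}\big),\qquad\rho+\tau\le2\Lambda.
\]
Iterating with $\tau=\frac12,\frac14,\dots$ we get $n(\Lambda)\le C_{*,\Lambda}\e$ for small $\e$, uniformly in $x_0$.

For a.e.\ $x_0$ we have $h(0)=0$, and hence $F(x_0)=(L_bh)(0)=-(A_bh)(0)$. We split the kernel of $A_b$ by means of $\psi(s/\Lambda)$. The inner part is bounded in $L^2$. The outer part composed with $E_b$ has $L^1$-norm at most $C_*/\Lambda$, again by \eqref{CZ}. Thus $|F(x_0)|\le C_{*,\Lambda}\e+C_*/\Lambda$. We fix $\Lambda$ so large that $|F|\le\frac12$ on $(\ell+5\Lambda,+\infty)$ for small $\e$.

{\em Step 2: the junction.} We translate $\ell$ to the origin. Note that $\ell\to+\infty$, $d\to1$, and $p\to p_*$ locally uniformly. Along a subsequence, $F$ converges weak-$*$ to some $F_\infty$. By (a),
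\begin{equation}\label{aa}
F(x)=-d\jb{p(x)}^{-3}(E^\circ_{p(x)}F)(x),\qquad x>0,
\end{equation}
so the convergence is locally uniform on $[0,+\infty)$. By (b), $U$ converges in $C^1_{\rm loc}((-\infty,0])$. We keep the letters $U,Y$ for the limits, and now take $d=1$ in $L_*,E_*$. Then $h=E_*F_\infty$ vanishes for $x>0$, we have $3U''=F_\infty$ for $x<0$, and $Y(0^-)=Y'(0^-)=0$.

The distribution $J^{-1}F_\infty=F_\infty-3U''$ is supported in $[0,+\infty)$. By \eqref{CZ}, applied to $J$, the function $F_\infty$ decays rapidly at $-\infty$. So does $h$, and therefore $h\in L^2$. Let $T=L_*-1+A_0$ and $H=Th$. Then $F_\infty=(1-A_0)h+H$, and Proposition \ref{prop-small}(ii) gives
\[
Y=h+KH\ \text{ on }\R,\qquad3Y''=H\ \text{ on }(-\infty,0).
\]
Let $\mathbf 1$ be the indicator function of $(-\infty,0)$ and $Y_-=\mathbf 1Y$. The two conditions at $0$ show that $Y_-$ has two derivatives in $L^2(\R)$, with $3Y_-''=\mathbf 1H$. Moreover $h=Y_--\mathbf 1KH$.

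By Proposition \ref{prop-small}(iii), $|T(\xi)|\le Cp_*$ and
\[
T(\xi)=4ip_*\xi-\tfrac32p_*^2+O\big(p_*(\xi^2+p_*^2)\big).
\]
Let $y_*=\|(p_*^2-\partial_x^2)Y_-\|_{L^2}$. From $H=TY_--T\mathbf 1KH$ we first get $\|H\|_{L^2}\le Cy_*$, provided $p_*$ is small. The same identity then gives
\[
\|3Y_-''-4p_*Y_-'+\tfrac32p_*^2Y_-\|_{L^2}\le Cp_*y_*.
\]
But $|-3\xi^2-4ip_*\xi+\frac32p_*^2|\ge c(\xi^2+p_*^2)$. So, for small $\eta$, we have $y_*=0$. Hence $H=0$, $h=0$ and $F_\infty=0$.

{\em Step 3: conclusion.} By Step 2 and \eqref{aa}, $F\to0$ uniformly on $(\ell,\ell+5\Lambda)$, and $U(\ell^-)\to0$. On $[-\ell,\ell]$ we have $3U''=F=U-\beta F$, and $|\beta F|\le\frac19$ by Proposition \ref{prop-small}(i). For small $\e$ the maximum principle gives $|U|\le\frac19$, so $|F|\le\frac29$ on this interval. Together with Step 1, this contradicts $\|F\|_\infty=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
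By Propositions \ref{prop-fix} and \ref{prop-zero}, for every small $\e$ there is an odd admissible solution $p$ of \eqref{front}. By that equation $w$ is continuous. Let us identify its limit at infinity.

We take $\tilde w=1/(2P)$, which equals $\e+O(\e^2)$ by \eqref{Iv}. Put $\varphi=w-\tilde w$ and $M_\infty=\limsup_{|x|\to\infty}|\varphi|$. We keep $\e$ fixed, use the notation of Lemma \ref{lem-out}, and let $x_0\to+\infty$. Subtracting \eqref{Iv2} from \eqref{front}, we get
\begin{equation}\label{diff}
R=A_b\varphi-d\jb p^{-3}w,
\end{equation}
that is,
\[
-L_b\varphi=R+d\lambda^{-3}\tilde w+d(\jb p^{-3}-\lambda^{-3})w.
\]
We apply $E_b$ and evaluate at $s=0$. Since $w\ge\e/2$ on the flank, $\int\jb p^{-3}ds=O(1/\lambda)$. Hence, by \eqref{E2}, the last two terms contribute $o(1)$.

For $|s|\le s_1$ we estimate $R$ by Lemma \ref{lem-out}. For $|s|>s_1$ we use \eqref{diff}. There
\[
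|A_b\varphi|=\Big|\int_\R\hat\Gamma_m(\sigma,0)\,\bar m\,d\sigma\Big|\le C_*M\jb s^3\le C_*\e M\jb s^5,
\]
and the term $d\jb p^{-3}w$ again contributes $o(1)$. By \eqref{E1} we conclude that
\[
|\varphi(x_0)|\le C_*\e M+o(1).
\]
A bounded set of values of $x$ has measure $o(1)$ in the variable $s$. Therefore $\limsup M\le CM_\infty$, and $M_\infty\le C_*\e M_\infty$. For small $\e$ this forces $M_\infty=0$, which is (b).

Proposition \ref{prop-class} now gives a classical solution satisfying (a). Property (c) holds because $\mu=\nu(\alpha)\sqrt\e$. Property (d) follows from Lemma \ref{lem-prof} and from
\[
\zeta''(0)=a(\alpha)\sqrt\e+O(\e/\eta).
\]
Finally, we apply Theorem \ref{thm-shoot} $n$ times, each time with $\bar a$ larger than all the previous values of $a$. The ranges of $a$ are then disjoint compact sets. For small $\e$, the $n$ resulting solutions have distinct values of $\zeta''(0)$. \qed

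\appendix

\section{Proof of Lemma \ref{lem-groove}}

The notation in this appendix is independent of Section \ref{sect-5}. Let $v=\dot p=-w$, $\sigma(p)=\mu+\frac12p^2$ and $\mathcal G(p)=p\sigma(p)$, so that $\mathcal G'=g$. For $\e=0$, Equation \eqref{ode} reads $3\ddot v+4p\dot v+3v^2+gv=0$. It is equivalent to
\[
3\dot v+4pv+\mathcal G(p)=H,\qquad\dot H=v^2,
\]
and the initial data are $(p,v,H)=(0,1,0)$. Let $[0,T)$ be the maximal interval of existence. We take the increasing function $H$ as variable when convenient. Put
\[
y=\mathcal G^{-1}(H),\qquad U=3v+\sigma(p),\qquad\mathcal A=\frac32v^2+\int_y^p(\mathcal G(p')-H)\,dp'\ge0.
\]
Direct computations give
\begin{equation}\label{AU}
\dot U=H-pU,\qquad d\mathcal A/dH=y-5p.
\end{equation}
In particular $U>0$. Hence $|v|<\sigma/3$ and $U<\sigma$ whenever $v<0$.

If $H$ is bounded, then $|p|\le C(1+\mathcal A)$, and $\mathcal A$ is bounded by \eqref{AU}. So the orbit is bounded and $T=+\infty$. On its $\omega$-limit set $H$ is constant, hence $v=0$ and $p=y>0$. This is the required convergence. We therefore suppose that $H\to+\infty$ as $t\to T$, and we derive a contradiction in three steps.

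{\em Step 1: at each local minimum of $p$ we have $p\le y/4$.} Let $\mathcal A_0(H)=\int_{y/4}^y(H-\mathcal G)\,dp'$. Since $\mathcal G(y)\le yg(y)$, we have $\mathcal A_0'\ge y/2$. At a minimum, $v=0$ and $p<y$. If $p>y/4$ there, then $\mathcal A<\mathcal A_0$. As long as this inequality holds, $p>y/4$ and $d\mathcal A/dH<-y/4$. So it persists, and $\mathcal A$ becomes negative, which is impossible.

{\em Step 2: $v$ changes sign at times arbitrarily close to $T$.} The zeros of $v$ are simple, since the orbit is not an equilibrium.

Suppose that $v<0$ near $T$. From $dH=|v||dp|\le\frac13\sigma|dp|$ we get $p\to-\infty$. Then $dU/d|p|\ge3|p|U/\sigma$ by \eqref{AU}, so $U/\sigma^3$ is eventually nondecreasing. This contradicts $U<\sigma$.

Suppose that $v>0$ near $T$. If $p$ were bounded, we would have $\frac d{dp}(v^2+H^2)\le C(1+v^2+H^2)$, and $H$ would be bounded. So $p\to+\infty$. For $p>0$ we have $3\,d\dot v/dp\le-g$ wherever $\dot v\ge0$. Hence eventually $\dot v<0$, so $v$ is bounded and $H=O(p)$. But then $\frac32\,d(v^2)/dp\le H-\mathcal G(p)\to-\infty$, which is absurd.

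{\em Step 3.} By Step 2 there are intervals on which $p$ decreases from a maximum to a minimum, with $H$ arbitrarily large. At the maximum $p>y$, and at the minimum $p\le y/4$. So $p=y=:y_0$ at some intermediate time. From then on, as long as $p\ge0$ and $v\le0$,
\[
H\le\mathcal G(y_0)+\tfrac13y_0\sigma(y_0)\le\mathcal G(\tfrac43y_0),
\]
and so $y/4\le y_0/3$. Thus $p$ passes through $y_0/2$ with $v<0$. On the way, $\dot U\ge\mathcal G(y_0)-\mathcal G(p)\ge0$ and $|v|\le\sigma/3$. Therefore
\[
\sigma(y_0/2)>U|_{p=y_0/2}\ge3\int_{y_0/2}^{y_0}\frac{\mathcal G(y_0)-\mathcal G(p)}{\sigma(p)}\,dp.
\]
We divide by $y_0^2$ and let $y_0\to+\infty$. This gives $\frac18\ge3\int_{1/2}^1(p^{-2}-p)\,dp=\frac{15}8$, a contradiction.

It remains to estimate $\theta(\mu)$ for large $\mu$. We rescale by \eqref{scal} to $\mu=1$; the initial value of $v$ becomes the reciprocal of the original $\mu$. The function
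\[
\mathcal V=\tfrac32v^2+\tfrac12(p-H)^2+2H^2+\tfrac18p^4-5v^3
\]
is comparable to $v^2+p^2+H^2$ near the origin. There it satisfies
\[
d\mathcal V/dH=\tfrac52p^3+20pv\le C\mathcal V.
\]
Hence the whole orbit stays within a distance $O(v(0))$ of the origin. In the original variables this gives $\theta(\mu)/\sqrt\mu=O(1/\mu)$. \qed

\end{document}
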